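\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage[margin=1.15in]{geometry}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\def\d{\,{\rm d}}
\def\e{\varepsilon}
\def\R{\mathbb R}
\def\D{\mathcal D}
\def\V{{\bf V}}
\def\tj{\tilde\jmath}
\def\su{\mathsf u}
\def\sw{\mathsf w}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{\bf Bean's critical state model as a limit of the time-dependent Ginzburg--Landau equations in nonsmooth domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the time-dependent Ginzburg--Landau equations in a planar Lipschitz domain with weak inhomogeneities on the scale of a vortex core, in a field much larger than the first critical field. We prove that, as the Ginzburg--Landau parameter tends to infinity in a suitable scaling, the electric field and the supercurrent satisfy an explicit nonlinear Ohm's law with a critical current. For slowly varying fields and large samples this yields Bean's critical state model, including its isotropic form. The convergence is global in time, the initial state may be any energy minimizer, and no regularity of the limit is assumed.
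\end{abstract}

\section{Introduction}

In Ginzburg--Landau theory the state of a superconductor is given by an order parameter $\psi$, a magnetic potential ${\bf A}$ and an electric potential $\phi$. For a long cylinder with cross-section $\Omega\subset\R^2$ in an axial field $H_\kappa$, they satisfy the time-dependent Ginzburg--Landau equations (TDGL) of Gor'kov and Eliashberg \cite{GE}. In the units of \cite{LY} these read
\begin{align}
&\eta\frac{\partial\psi}{\partial t}+\Big(\frac i\kappa\nabla+{\bf A}\Big)^2\psi+c_\kappa(x)(|\psi|^2-1)\psi+i\eta\kappa\psi\phi=0,\label{GL1}\\
&\frac{\partial{\bf A}}{\partial t}+\nabla\times(\nabla\times{\bf A})+\nabla\phi+{\rm Re}\Big[\psi^*\Big(\frac i\kappa\nabla+{\bf A}\Big)\psi\Big]=\nabla\times H_\kappa,\label{GL2}\\
&\Big(\frac i\kappa\nabla+{\bf A}\Big)\psi\cdot{\bf n}=0,\qquad\nabla\times{\bf A}=H_\kappa\qquad\mbox{on }\partial\Omega.\label{GL3}
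\end{align}
Here $\eta>0$ is fixed and $\kappa$ is the Ginzburg--Landau parameter. In a homogeneous material $c_\kappa=1$. Variations of $c_\kappa$ make the core energy of a vortex depend on its position, and so can pin it.

The equations are well posed in smooth domains \cite{CHL}. Li and Zhang \cite{LZ}, Li and Yang \cite{LY} and Li \cite{Li} extended this to domains with corners and edges, in order to justify simulations of real samples. A central purpose of such simulations is to understand how a sample traps flux and carries current without resistance. In practice these effects are described by Bean's critical state model \cite{Bean}: the current satisfies $|{\bf J}|\le J_c$, the electric field points along ${\bf J}$, and it vanishes where $|{\bf J}|<J_c$. Prigozhin \cite{Pri} formulated this model as a variational inequality. It is the last member of Chapman's formal hierarchy \cite{Cha}, which starts from the TDGL and passes through the vortex density model of \cite{CRS}.

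The earlier steps of that hierarchy have been studied rigorously. The motion of finitely many vortices was derived in \cite{Spirn,SS04}, and with pinning in \cite{ST}. Mean-field limits were proved in \cite{KS,Ser}, and with pinning by Duerinckx and Serfaty \cite{DS}, whose work is closest to ours. In these papers the drag on a vort, unlike that in \eqref{GL1}--\eqref{GL2} with $\eta$ fixed, is proportional to $\log\kappa$. The results of \cite{Ser,DS} avoid boundaries, because of the entry and exit of vortices, and require a smooth limit. A critical current should arise when the pinning oscillates rapidly. That problem is described in \cite{DS} as largely open, and conjectures are formulated there. To our knowledge the critical state model has not been derived from the TDGL before.

In this paper we give such a derivation. Starting from a ground state in a large field, we vary the applied field and prove that, in the limit $\kappa\to\infty$,
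$$
{\bf E}=\partial_t{\bf J}+\V({\bf J}).
$$
The monotone function $\V$ is computed from the vortex core and the inhomogeneity, and it vanishes on a set of subcritical currents. Bean's model is the slow limit of this law. The domain is any Lipschitz domain, and nothing is assumed about the vortices near its boundary.

The proof combines several known ideas: the ball construction \cite{Jer,San}, the Pohozaev bound on the potential energy \cite{BBH}, the classification of entire solutions \cite{BMR,Mir}, the energetic approach to limits of gradient flows \cite{SS04}, and Minty's monotonicity argument \cite{Lions}. The drag coefficient is the one found formally by Gor'kov and Kopnin \cite{GK}. That a particle in a rapidly oscillating potential feels dry friction is classical \cite{ACJ,Mie}. The main new step is to show that almost every vortex of the full system behaves as such a particle, under a force that is constant while it crosses many periods of the inhomogeneity.

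The result has limitations. It is two-dimensional. The inhomogeneity is, in each grain of the sample, a sum of two orthogonal periodic patterns. The field and the pinning strength must lie in the range \eqref{scal} below. Bean's model is reached by successive limits, with $\kappa\to\infty$ first.

\section{Main results}

Let $\Omega\subset\R^2$ be a bounded Lipschitz domain, and let $\|\cdot\|_p$ denote the norm of $L^p(\Omega)$. We write $F^\perp=(-F_2,F_1)$ and $\nabla^\perp=(-\partial_2,\partial_1)$, so that $\nabla\times h=-\nabla^\perp h$ for a scalar $h$.

\begin{definition}\label{def}{\bf(Weak solution)}
A triple $(\psi,{\bf A},\phi)$ is a weak solution of \eqref{GL1}--\eqref{GL3} if, for every $T>0$,
\begin{align*}
&\psi\in L^\infty(0,T;H^1)\cap H^1(0,T;L^2),\quad|\psi|\le1,\quad\phi\in L^2(0,T;H^1),\\
&{\bf A}\in H^1(0,T;L^2),\quad\nabla\times{\bf A}-H_\kappa\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1_0),
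\end{align*}
\eqref{GL2} holds a.e., and the variational form of \eqref{GL1} holds for a.e.\ $t$ and all test functions in $H^1\cap L^\infty$.
\end{definition}

The Lorentz gauge solutions of \cite{LZ,LY,Li} have this regularity, and a bounded positive coefficient $c_\kappa$ does not affect their construction. Our results hold for every weak solution.

\medskip\noindent{\it The scaling.}
Put $L=\log\kappa$. Let $n=n(\kappa)$ and $N=N(\kappa)$ satisfy, as $\kappa\to\infty$,
\begin{equation}\label{scal}
n\ge L^4,\qquad n\log n\ll N^2\ll nL .
\end{equation}
Let $H$ be Lipschitz on $\Omega\times[0,T]$ for every $T$, with $H(\cdot,0)=0$, and set
\begin{equation}\label{data}
H_\kappa(x,t)=\frac{n+NH(x,nt/\kappa^2)}{\kappa},\qquad c_\kappa=1+\frac{4N}{\kappa}W_\kappa .
\end{equation}
The sample then contains about $n|\Omega|/2\pi$ vortices. Since the first critical field is $H_{c_1}\sim L/2\kappa$, the mean field $n/\kappa$ can range from order $L^3H_{c_1}$ to $\kappa^{o(1)}H_{c_1}$. The lower bound on $N$ makes the pinning force larger than the force between neighbouring vortices. The upper bound is technical: it leaves too little energy to merge a positive fraction of the vortices.

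\medskip\noindent{\it The inhomogeneity.}
Let $\Omega_1,\dots,\Omega_k$ be disjoint open sets, the grains, which cover $\Omega$ up to a null set. Each grain carries a unit vector $e_l$. Let $g$ be an even Lipschitz function of period $\ell$. We assume that $|W_\kappa|+\kappa^{-1}|\nabla W_\kappa|\le C$ in $\Omega$, and that on each compact subset of $\Omega_l$, for $\kappa$ large,
$$
W_\kappa(x)=g(\kappa x\cdot e_l)+g(\kappa x\cdot e_l^\perp).
$$

\noindent{\it The effective law.}
Let $U=f(r)e^{i\theta}$ be the radial vortex, which solves $-\Delta U=(1-|U|^2)U$ in $\R^2$, with $1-f^2=O(r^{-2})$ and $f'=O(r^{-3})$ at infinity. Define
\begin{equation}\label{beta}
\beta=\frac1{2\pi}\min_p\int_{\R^2}\big(\eta|\partial_1U-ipU|^2+|\nabla p|^2\big),\qquad
\bar g(y)=\frac1{2\pi}\int_{\R^2}(1-|U(z)|^2)^2g(y+z_1)\d z,
\end{equation}
where $p$ ranges over real functions. Then $0<\beta<\infty$ and $\bar g\in W^{2,\infty}$. Let $J_c=\max\bar g'=-\min\bar g'$, and
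$$
v(F)=0\ \ \mbox{if }|F|\le J_c,\qquad v(F)=\frac1\beta\Big(\frac1\ell\int_0^\ell\frac{\d y}{F-\bar g'(y)}\Big)^{-1}\ \ \mbox{if }|F|>J_c .
$$
The function $v$ is odd, continuous and nondecreasing, and $|\beta v(F)-F|\le J_c$. For example, if $g$ is a cosine of sufficiently long period, then $J_c>0$ and $\beta v(F)={\rm sgn}(F)(F^2-J_c^2)_+^{1/2}$. Finally, let
$$
\V(F)=\V(x,F)=v(F\cdot e_l)\,e_l+v(F\cdot e_l^\perp)\,e_l^\perp\qquad\mbox{for }x\in\Omega_l .
$$
The limit problem is
\begin{equation}\label{lim}
\partial_t(h-\Delta h+H)=\nabla\cdot\V(\nabla h),\qquad h|_{\partial\Omega}=0,\qquad h(\cdot,0)=0 .
\end{equation}
It is a forced gradient flow of a convex functional in $H_0^1$, so it has a unique solution $h\in H^1(0,T;H^1_0)$.

We rescale the induced field, the supercurrent and the electric field as
$$
h_\kappa=\frac\kappa N(\nabla\times{\bf A}-H_\kappa),\quad
{\bf J}_\kappa=-\frac\kappa N{\rm Re}\Big[\psi^*\Big(\frac i\kappa\nabla+{\bf A}\Big)\psi\Big],\quad
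{\bf E}_\kappa=-\frac{\kappa^3}{nN}\Big(\frac{\partial{\bf A}}{\partial t}+\nabla\phi\Big),
$$
with the right-hand sides evaluated at time $\kappa^2t/n$.

\begin{theorem}\label{T1}{\bf(Ohm's law with a critical current)}
Assume \eqref{scal}--\eqref{data}. Let $(\psi,{\bf A},\phi)$ be weak solutions whose initial values satisfy
\begin{equation}\label{init}
\frac{\kappa^2}2\int_\Omega\Big(\Big|\Big(\frac i\kappa\nabla+{\bf A}\Big)\psi\Big|^2+\frac{c_\kappa}2(1-|\psi|^2)^2+|\nabla\times{\bf A}-H_\kappa|^2\Big)\le\frac12|\Omega|nL+o(N^2).
\end{equation}
Let $h$ solve \eqref{lim} and put ${\bf J}=\nabla\times h$. Then, for every $T>0$, as $\kappa\to\infty$,
$$
h_\kappa\to h\ \mbox{ in }L^2(\Omega\times(0,T)),\qquad{\bf J}_\kappa\to{\bf J}\ \mbox{ in }L^1(\Omega\times(0,T)),
$$
and ${\bf E}_\kappa\to\partial_t{\bf J}+\V({\bf J})$ in the sense of distributions.
\end{theorem}

Every minimizer of the energy in \eqref{init} satisfies \eqref{init}. To see this, take a square lattice $Z$ with cells of area $2\pi/n$, and a periodic solution of $-\Delta\Gamma_0=2\pi\sum_{z\in Z}\delta_z-n$. Choose $\kappa\nabla\times{\bf A}=n$, $\nabla\theta=\kappa{\bf A}-\nabla^\perp\Gamma_0$ and $\psi=\min(1,\kappa\,{\rm dist}(x,Z))e^{i\theta}$. Each cell contributes at most $\pi L+C$, and at most $n|\Omega|/2\pi+C\sqrt n$ cells meet $\Omega$. The total is at most $\frac12|\Omega|nL+Cn$.

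For a closed convex set $\mathcal K\subset H^1_0$, Bean's problem \cite{Pri} is to find $h\in H^1(0,T;L^2)$ with
\begin{equation}\label{bean}
h(0)=0,\qquad h(t)\in\mathcal K,\qquad\int_\Omega\partial_t(h+H)(z-h)\ge0\quad\mbox{for all }z\in\mathcal K .
\end{equation}
We use the two sets
$$
\mathcal K_{\rm gr}=\{z\in H_0^1:|\nabla z\cdot e_l|,\,|\nabla z\cdot e_l^\perp|\le J_c\mbox{ in each }\Omega_l\},\qquad
\mathcal K_{\rm iso}=\{z\in H_0^1:|\nabla z|\le J_c\}.
$$
Apply Theorem \ref{T1} to the large sample $\Omega/\lambda$ and the slow field $\lambda^{-1}H(\lambda x,\nu\lambda^2t)$, and write its limit as $\lambda^{-1}h_{\nu,\lambda}(\lambda x,\nu\lambda^2t)$.

\begin{theorem}\label{T2}{\bf(Bean's model)}
Let $J_c>0$ and $T>0$.

{\rm(i)} As $(\nu,\lambda)\to0$, $h_{\nu,\lambda}$ converges in $C([0,T];L^2)$ to the unique solution of \eqref{bean} with $\mathcal K=\mathcal K_{\rm gr}$.

{\rm(ii)} There is a sequence of grain structures, independent of $H$, for which these solutions converge in $C([0,T];L^2)$ to the solution of \eqref{bean} with $\mathcal K=\mathcal K_{\rm iso}$.
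\end{theorem}

For a spatially uniform, increasing $H$, the limit in (ii) is Bean's profile
$$
H+h=\big(H(t)-J_c\,{\rm dist}(x,\partial\Omega)\big)_+ .
$$

\section{Proof of Theorem \ref{T1}}

We first show that at most times almost all vortices are isolated and of degree one. We then derive the motion of one such vortex by a blow-up argument. Summing over the vortices gives an inequality from which monotonicity identifies the limit.

Put $\e=1/\kappa$. Constants $C$ are independent of $\kappa$, and $n^C$ denotes a fixed power of $n$. By \eqref{scal}, $L\ll N\ll n$ and $\e^\alpha n^C\to0$ for every $\alpha>0$. We fix $T$ and work on the time interval $(0,T+1)$.

\subsection{The rescaled equations}

The gauge transformation generated by $\int_0^t\phi$ preserves Definition \ref{def}, so we may take $\phi=0$. Let $(u,a)=(\psi,\kappa{\bf A})(x,\kappa^2t/n)$, $c=c_\kappa$ and $\la z,z'\ra={\rm Re}(z^*z')$. Define
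\begin{gather*}
D=\nabla-ia,\qquad b=\nabla\times a=n+N(H+h_\kappa),\qquad j=\la iu,Du\ra=N{\bf J}_\kappa,\\
P=\e^{-2}(1-|u|^2)^2,\qquad e=\tfrac12|Du|^2+\tfrac14cP,\qquad G=\int_\Omega\big(e+\tfrac12N^2h_\kappa^2\big),\\
w=(w^u,w^a)=\frac nN(\partial_tu,\partial_ta),\qquad|w|^2=\eta|w^u|^2+\e^2|w^a|^2,\qquad\D=\int_\Omega|w|^2 .
\end{gather*}
Pairs such as $w$ carry the inner product associated with $|w|^2$. The left side of \eqref{init} is $G(0)$, and the equations become
\begin{equation}\label{eq}
\eta Nw^u=D\cdot Du+\e^{-2}c(1-|u|^2)u,\qquad\e^2Nw^a=N\nabla^\perp h_\kappa+j .
\end{equation}
They imply
\begin{equation}\label{con}
\e^2N\,\nabla\cdot w^a=\nabla\cdot j=\eta N\la iu,w^u\ra .
\end{equation}

Fix a smooth function $\gamma$ with $\gamma(0)=0$ and $\gamma=1$ on $[\frac14,1]$, always evaluated at $|u|^2$. The modified current, the vorticity and the vortex flux are
$$
\tj=\frac{\gamma}{|u|^2}\,j,\qquad\mu=2\gamma'\la iD_1u,D_2u\ra+(1-\gamma)b,\qquad m=\big(2\gamma'\la iw^u,Du\ra+(1-\gamma)w^a\big)^\perp .
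$$
Both $\mu$ and $m$ vanish where $|u|\ge\frac12$. With $\tj_0=\gamma|u|^{-2}\la iu,\partial_tu\ra$, differentiation gives
\begin{equation}\label{far}
\nabla\times\tj+b=\mu,\qquad\partial_t\tj+\partial_ta=\nabla\tj_0-\frac Nn\,m^\perp .
\end{equation}
These identities extend to weak solutions by mollification.

On a disc we write $a=\nabla\vartheta+a^c$, with $a^c$ divergence-free and tangent to the boundary, and put $u^c=e^{-i\vartheta}u$. Then $a^c\in H^1$. Interior estimates, first in $W^{2,3/2}$ and then in $H^2$, give $u^c\in H^2_{\rm loc}$ for a.e.\ $t$. This justifies the gauge-invariant computations below.

The stress tensor $S_{kl}=\la D_ku,D_lu\ra-e\,\delta_{kl}$ satisfies
\begin{equation}\label{stress}
\nabla\cdot S=\eta N\la w^u,Du\ra-b\,j^\perp-\tfrac14P\nabla c .
\end{equation}
We define the friction $\Gamma$ and the total resisting force $\Phi$ by
$$
\Gamma_k=\big\la w,\,(-D_ku+i\tj_ku,\ \nabla\tj_k)\big\ra,\qquad\Phi=\Gamma+\e P\,\nabla W_\kappa .
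$$
By \eqref{con}, $\eta\la w^u,D_ku\ra=-\Gamma_k+\e^2\nabla\cdot(\tj_kw^a)$. Hence, for Lipschitz vector fields $X$ with compact support,
\begin{equation}\label{force}
N\int\Phi\cdot X=\int(S-N\e^2\,\tj\otimes w^a):\nabla X-\int b\,j^\perp\cdot X .
\end{equation}

All the errors will be measured by
$$
q=P+\e^2|DDu|^2+\e^2|Du|^4+\big|\nabla|u|^2\big|^2 .
$$
Where $|u|\le\frac12$ we have $\e^{-2}+|Du|^2\le Cq$. Elsewhere $|Du-i\tj u|=|\nabla|u||$. Also $|\nabla\tj|\le C(|Du|^2+|DDu|)$. Therefore
\begin{equation}\label{ptw}
|m|+|\Phi|\le C|w|q^{1/2}+Cq,\qquad\big|S-j\otimes j+\tfrac12|j|^2{\rm Id}\big|\le Cq .
\end{equation}

\subsection{Some preliminary lemmas}

The first lemma collects the published results that we use.

\begin{lemma}\label{known}
{\rm(i) \cite{BMR,Mir}} Let $\su$ be a bounded solution of $-\Delta\su=(1-|\su|^2)\su$ in $\R^2$. If $\int(1-|\su|^2)^2$ is finite, it equals $2\pi d^2$, where $d\in\mathbb Z$ is the degree at infinity. If $|d|=1$, then $\su$ or $\su^*$ has the form $e^{i\alpha}U(\cdot-\xi)$.

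{\rm(ii) \cite[Chapter 4]{SS}} Given finitely many closed discs of total radius $r_0$, there are families $\mathcal B(s)$, $s\ge0$, of disjoint closed discs of total radius at most $e^sr_0$, such that $\mathcal B(0)$ covers the given discs. As $s$ increases, each disc is dilated about its centre at the rate $e^s$, except at finitely many $s$ at which some discs are replaced by one containing them.

{\rm(iii) \cite{JK}} The operator $-\Delta$, and hence by the Fredholm alternative $1-\Delta$, is an isomorphism from $W_0^{1,3/2}(\Omega)$ onto $W^{-1,3/2}(\Omega)$.
\end{lemma}

\begin{lemma}\label{energy}
For a.e.\ $t$,
\begin{equation}\label{en}
G(t)+\frac{N^2}n\int_0^t\D\le G(0)-N^2\int_0^t\!\!\int_\Omega h_\kappa\,\partial_tH .
\end{equation}
\end{lemma}
\begin{proof}
Let $t'=(t-\tau)_+$. Primes denote values at time $t'$, and $[u]=u'-u$, and so on. We have $D'u'-Du=D[u]-i[a]u-i[a][u]$, and $z\mapsto\frac14(1-|z|^2)^2+\frac12|z|^2$ is convex. Testing \eqref{eq} with $([u],[a])$ therefore gives
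$$
G(t')-G(t)\ge-N\!\int\la w,([u],[a])\ra-N^2\!\int h_\kappa[H]-\|[a]\|_2\|[u]Du\|_2-C\e^{-2}\|[u]\|_2^2 .
$$
Integrate over $(0,t_1)$, divide by $\tau$ and let $\tau\to0$. The left side is $G(0)-\tau^{-1}\int_{t_1-\tau}^{t_1}G$. The difference quotients converge in $L^2$, and $[u]Du\to0$ in $L^2$ by dominated convergence.
\end{proof}

By Gronwall's inequality and \eqref{init},
\begin{equation}\label{crude}
G\le CnL,\qquad\|b\|_2\le Cn,\qquad\int_0^{T+1}\D\le CnL\le n^2 .
\end{equation}
We call $t$ a {\it good time} if \eqref{eq} and \eqref{en} hold at $t$ and $\D(t)\le n^5$. The remaining, {\it bad}, times have measure at most $n^{-3}$. At a good time, \eqref{eq} gives
\begin{equation}\label{good}
\|N\nabla^\perp h_\kappa+j\|_2\le\e n^4,\qquad\|h_\kappa\|_{H^1}^2\le CL,\qquad\|b\|_4\le Cn .
\end{equation}

To {\it blow up} at a point $x^0$ with $B_{n\e}(x^0)\subset\Omega$ means to use the variable $y=(x-x^0)/\e$, to replace $(a,w^u,w^a)$ by $(\e a,\e w^u,\e^2w^a)$, and to pass to the gauge $(u^c,a^c)$ on $\{|y|<n\}$. Integrals of $|w|^2$, $P$, $q$, $\mu$, $m$ and $\Phi$ are unchanged. In the new variables, \eqref{crude} and the interior estimates give
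\begin{equation}\label{reg}
\|a^c\|_{H^1(B_n)}\le C\e n^2,\qquad\|u^c\|_{H^2(B_R)}\le C_R\big(1+\e N\|w\|_{L^2(B_{2R})}\big).
\end{equation}
At good times $u^c$ is thus bounded in $H^2_{\rm loc}\subset C^{1/2}_{\rm loc}$.

\begin{lemma}\label{qlem}
Let $\zeta$ be Lipschitz, with compact support in $\Omega$ and $0\le\zeta\le1$. For a.e.\ $t$,
\begin{equation}\label{q1}
\int\zeta^4q\le C\int\zeta^4P+C\e^2\big(\|\nabla\zeta\|_4^4+n^2+N^2\D\big).
\end{equation}
There is a constant $\theta_0\in(0,\frac12)$ such that, at a good time at which $1-|u|^2\le\theta_0$ on the support of $\zeta$,
\begin{equation}\label{q2}
\int\zeta^4q\le C\e^2\Big(\big\||\nabla\zeta|\,\tj\,\big\|_{4/3}^4+\|\nabla\zeta\|_4^4+n^C\Big).
\end{equation}
\end{lemma}
\begin{proof}
Integration by parts, $|u|\le1$ and $[D_1,D_2]=-ib$ give
\begin{align*}
\int\zeta^4|Du|^4&\le C\int\big(\zeta^4|Du|^2|DDu|+\zeta^3|\nabla\zeta||Du|^3\big),\\
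\int\zeta^4|DDu|^2&\le\int\zeta^4\big(|D\cdot Du|^2+b^2+C|b||Du|^2\big)+C\int\zeta^3|\nabla\zeta||Du||DDu|,\\
\int\zeta^4\big|\nabla|u|^2\big|^2&\le C\int(1-|u|^2)\big(\zeta^4|Du|^2+\zeta^4|D\cdot Du|+\zeta^3|\nabla\zeta||Du|\big).
\end{align*}
By \eqref{eq}, $\e^2|D\cdot Du|^2\le CP+C\e^2N^2|w|^2$. Young's inequality now yields \eqref{q1}.

Under the hypothesis of \eqref{q2} we have $\mu=0$ and $j=|u|^2\tj$ on the support of $\zeta$. Hence
$$
\nabla\times(\zeta\tj)=\nabla^\perp\zeta\cdot\tj-\zeta b,\qquad
\nabla\cdot(\zeta\tj)=\nabla\cdot\big((1-|u|^2)\zeta\tj\big)+\nabla\zeta\cdot j+\zeta\,\nabla\cdot j .
$$
The Calder\'on--Zygmund and Hardy--Littlewood--Sobolev inequalities and \eqref{con} give
$$
\|\zeta\tj\|_4\le C\theta_0\|\zeta\tj\|_4+C\big\||\nabla\zeta|\,\tj\,\big\|_{4/3}+n^C,
$$
and we fix $\theta_0$ so that the first term is absorbed. The modulus satisfies
$$
\Delta|u|+\e^{-2}c|u|(1-|u|^2)=|u||\tj|^2+\eta N\la u/|u|,w^u\ra .
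$$
Testing with $\zeta^4(1-|u|)$ gives $\int\zeta^4P\le C\e^2(\|\zeta\tj\|_4^4+\|\nabla\zeta\|_4^4+n^C)$. With \eqref{q1} this proves \eqref{q2}.
\end{proof}

\subsection{Counting the vortices}

Let $\Omega^k=\{x\in\Omega:{\rm dist}(x,\partial\Omega)>k/L\}$ and ${\bf k}=\nabla h_\kappa\,1_{\{|\nabla h_\kappa|\le n\}}$.

\begin{lemma}\label{lower}
At every good time,
$$
G\ge\frac12|\Omega|nL+\frac{N^2}2\int_\Omega(h_\kappa^2+|{\bf k}|^2)-Cn\log n .
$$
\end{lemma}
\begin{proof}
Let $\Sigma=\{x\in\Omega^1:1-|u|^2\ge n^{-10}\}$. By \eqref{eq},
$$
\e^{-2}c|u|^2(1-|u|^2)=|Du|^2+\eta N\la u,w^u\ra-\tfrac12\Delta|u|^2 .
$$
Test this with $\min(1-|u|^2,n^{-10})$ times a cutoff that equals one on $\Omega^2$ and is supported in $\Omega^1$. The term containing $|\nabla|u|^2|^2$ has a favourable sign, and we obtain
\begin{equation}\label{off}
\int_{\Omega^2\setminus\Sigma}P\le Cn^{-10}n^{7/2}=o(1).
\end{equation}

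By the H\"older bound in \eqref{reg}, $\int_{B_\e(x)}P\ge n^{-60}/C$ for $x\in\Sigma$. Hence the $\e$-neighbourhood of $\Sigma$ is covered by discs of radius $3\e$ and total radius at most $\e n^{62}$. Grow them by Lemma \ref{known}(ii) up to $s_*=L-72\log n$, when the total radius is at most $n^{-10}$. Keep only the discs of $\mathcal B(s_*)$ that meet $\Omega^2$, and the earlier discs inside them. Their union $\mathcal U$ lies in $\Omega^1$.

For $B\in\mathcal B(s)$ of radius $r$ we have $|u|^2>1-n^{-10}$ on $\partial B$, so $\int_B\mu=2\pi d_B$ with $d_B\in\mathbb Z$. Put
$$
M_B=\max\Big(\pi d_B^2,\ \frac12\int_BP\Big).
$$
The circulation of $\tj$ on $\partial B$ is $2\pi d_B-\int_Bb$, and $|\int_Bb|\le Cn^{-9}$. The Cauchy--Schwarz inequality gives
$$
r\int_{\partial B}e\ge(1-Cn^{-9})\pi d_B^2 .
$$
Next integrate $\nabla\cdot S$ over $B$ against the position vector relative to the centre. Since ${\rm tr}\,S=-\frac12cP$ and $S{\bf n}\cdot{\bf n}\ge-e$,
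$$
r\int_{\partial B}e\ge\frac12\int_BcP-r\int_B|\nabla\cdot S| .
$$
By \eqref{stress}, $\|\nabla\cdot S\|_1\le Cn^{9/2}$. Summing over the discs and integrating in $s$, we find
\begin{equation}\label{balls}
\int_{\mathcal U}e\ge\int_0^{s_*}\Big((1-n^{-1})\sum_{\mathcal B(s)}M_B-n^{-1}\Big)\d s .
\end{equation}

Choose any point $x_B$ in each disc. Since $\|\mu\|_1\le n^2$, every Lipschitz $\varphi$ supported in $\Omega^3$ satisfies
\begin{equation}\label{jac}
2\pi\sum_{\mathcal B(s)}\varphi(x_B)d_B=\int(\varphi b-\nabla^\perp\varphi\cdot\tj)+O(n^{-8}\|\nabla\varphi\|_\infty).
\end{equation}
Take for $\varphi$ a cutoff $\chi$ with $0\le\chi\le1$, $\chi=1$ on $\Omega^4$ and $|\nabla\chi|\le CL$. Then $\|\nabla\chi\|_2^2\le CL$, while $\|\tj\|_2+\|b-n\|_2\le C\sqrt{nL}$. As $n\ge L^4$, for every $s$,
\begin{equation}\label{count}
\sum_{\mathcal B(s)}M_B\ge\pi\sum_{\mathcal B(s)}\chi(x_B)d_B\ge\frac12|\Omega|n-\frac{Cn}L .
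\end{equation}
Thus $\int_{\mathcal U}e\ge\frac12|\Omega|nL-Cn\log n$. Outside $\mathcal U$ we use $|Du|\ge|j|$ and \eqref{good}. Finally $N^2\int_{\mathcal U}|{\bf k}|^2\le n^4|\mathcal U|=o(1)$.
\end{proof}

Combining Lemmas \ref{energy} and \ref{lower} with \eqref{init} and $n\log n\ll N^2$, we obtain, uniformly at good times,
\begin{equation}\label{sharp}
\frac12\int_\Omega(h_\kappa^2+|{\bf k}|^2)+\frac1n\int_0^t\D\le-\int_0^t\!\!\int_\Omega h_\kappa\partial_tH+o(1).
\end{equation}
Bad times contribute $o(1)$ to the right side. Gronwall's inequality therefore shows that, at good times,
\begin{equation}\label{apriori}
\|h_\kappa\|_2+\|{\bf k}\|_2\le C,\qquad G\le\frac12|\Omega|nL+CN^2,\qquad\mbox{and}\qquad\int_0^T\D\le Cn .
\end{equation}

\begin{lemma}\label{simple}
Let $\rho=\e^{1/10}$. At every good time there is a family of disjoint discs $B\subset\Omega^2$, called simple, each containing a zero $x_B$ of $u$, with the following properties. The error terms are uniform in time.

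{\rm(i)} $\int_B\mu=2\pi$ and $\int_BP\le3\pi$. If $x\in B$ and $|u(x)|\le\frac12$, then $B_{8\rho}(x)\subset B$.

{\rm(ii)} There are $n|\Omega|/2\pi+o(n)$ simple discs, and $2\pi\sum\varphi(x_B)=n\int\varphi+o(n)$ for $\varphi\in C_c(\Omega)$.

{\rm(iii)} $\int_{\Omega^2}P\le n|\Omega|+o(n)$, and $\int\varphi P\le n\int\varphi+o(n)$ for $0\le\varphi\in C_c(\Omega)$.
\end{lemma}
\begin{proof}
By \eqref{balls}, \eqref{count}, \eqref{apriori} and $N^2\ll nL$, there is an $s\in[s_*-L/20,s_*]$ with
$$
\sum_{\mathcal B(s)}M_B\le\tfrac12|\Omega|n+o(n),\qquad\mbox{and hence}\qquad\sum_{\mathcal B(s)}\big(M_B-\pi\chi(x_B)d_B\big)=o(n).
$$
Call $B\in\mathcal B(s)$ simple if $B\subset\Omega^2$, $d_B=1$ and $\int_BP\le3\pi$. Such a disc contains a zero of $u$, which we take as $x_B$. For $x\in\Sigma\cap B$ the growth process gives $B_{e^s\e}(x)\subset B$, and $e^s\e\ge\e^{1/20}n^{-72}\ge8\rho$. This proves (i).

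A simple disc contributes at least $M_B-\pi\ge0$ to the last sum. Any other disc contributes at least $M_B/3$; note that $\chi=0$ on the discs not contained in $\Omega^2$. Hence
$$
\sum_{\rm simple}(M_B-\pi)+\sum_{\rm not\ simple}M_B=o(n).
$$
Now (ii) follows from \eqref{jac} and \eqref{count}, and (iii) from (ii), \eqref{off} and $\int_BP\le2M_B$.
\end{proof}

\subsection{The motion of a single vortex}

Let $\Lambda,\Theta\ge1$. Divide the time axis into intervals $I$ of length $\Theta\e n/N$. Call $I$ {\it admissible} if $|I|^{-1}\int_I\D\le n^2$. The bad times then fill at most a fraction $n^{-3}$ of $I$, and we choose a good time $t_I\in I$. A pair $(I,B)$ is {\it tame} if $I$ is admissible, $B$ is simple at time $t_I$, and
$$
\frac1{|I|}\int_I\int_B|w|^2\le\Lambda .
$$

\begin{lemma}\label{single}
Let $Y$ be a continuous vector field with compact support in $(\bigcup_l\Omega_l)\times(0,T)$, and let $X=\V(Y)$. Given $\Lambda\ge1$ and $\delta>0$, there are $\Theta$ and $R\ge1/\delta$ such that, for small $\e$, every tame pair satisfies
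\begin{align}
&\frac1{|I|}\int_I\int_{B_{R\e/2}(x_B)}P\ge2\pi-\delta,\label{s1}\\
&\frac1{|I|}\int_I\int_{B_{R\e}(x_B)}\big(-|w|^2+Y\cdot m+X\cdot\Phi\big)\le2\pi(Y\cdot X)(x_B,t_I)+\delta .\label{s2}
\end{align}
\end{lemma}
\begin{proof}
Fix $\Theta$ and take a sequence of tame pairs with $\e\to0$. We pass to subsequences freely. Rescale $I$ to $0<s<\Theta$, so that after a blow-up $w$ is the derivative of $(u,a)$ with respect to $s$. We may assume that the rescaled $t_I$ converges to some $s_0$.

\smallskip{\it Step 1: compactness.}
Blow up at points $x^0$ with $B_\rho(x^0)\subset B$, normalizing $\vartheta$ to have mean zero on the unit disc. In the new gauge
$$
w=(\partial_su^c+ip_\e u^c,\ \nabla p_\e+\partial_sa^c),\qquad p_\e=\partial_s\vartheta .
$$
The fields $\nabla p_\e$ and $\partial_sa^c$ are orthogonal in $L^2(B_n)$. By tameness, $p_\e$ is bounded in $L^2(0,\Theta;H^1_{\rm loc})$. By \eqref{reg}, $u^c$ is then bounded in $H^1(0,\Theta;L^2_{\rm loc})\cap L^2(0,\Theta;H^2_{\rm loc})$, and $a^c\to0$ in $L^\infty(0,\Theta;H^1)$. Hence $u^c\to\su$ in $C([0,\Theta];L^2_{\rm loc})\cap L^2(0,\Theta;H^1_{\rm loc})$.

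In the blown-up form of \eqref{eq} the time derivative carries the factor $\e N\to0$, and $c\to1$. So $\Delta u^c$ converges strongly in $L^2_{\rm loc}$, and each $\su(s)$ is an entire solution as in Lemma \ref{known}(i). It follows that $u^c\to\su$ in $L^2(0,\Theta;H^2_{\rm loc})$. Since $|u^c|\le1$, the Gagliardo--Nirenberg inequality gives $\nabla u^c\to\nabla\su$ in $L^4_{\rm loc}$. Along good times the convergence also holds in $H^1_{\rm loc}$ and locally uniformly, by \eqref{reg}.

Moreover, $w$ converges weakly to $\sw=(\partial_s\su+ip\su,\nabla p)$, where
\begin{equation}\label{conlim}
\int_0^\Theta\!\!\int_{\R^2}|\sw|^2\le\Lambda\Theta,\qquad\nabla\cdot\sw^a=\eta\la i\su,\sw^u\ra
\end{equation}
by \eqref{con}. The densities $m$ and $\Gamma$ are linear in $w$, with coefficients that converge strongly in $L^2_{\rm loc}$. So they converge weakly to the same expressions in $(\su,\sw)$.

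We have $\int(1-|\su(s_0)|^2)^2\le3\pi$, and $\partial_s|\su|^2=2\la\su,\sw^u\ra\in L^2(\R^2\times(0,\Theta))$. Thus $\int(1-|\su(s)|^2)^2$ is finite and continuous in $s$. By Lemma \ref{known}(i) it is constant, equal to $0$ or $2\pi$. If $x^0=x_B$, it equals $2\pi$, because $\su(0,s_0)=0$. If $|x^0-x_B|/\e\to\infty$, at most $\pi$ is left at time $s_0$, and so $|\su|\equiv1$. Consequently there is an $R_0$ such that, for small $\e$ and all good times in $I$,
\begin{equation}\label{free}
1-|u(x)|^2\le\theta_0\qquad\mbox{whenever }B_\rho(x)\subset B\mbox{ and }|x-x_B|\ge R_0\e .
\end{equation}

From now on $x^0=x_B$. By \eqref{free} and Lemma \ref{simple}(i), all the vorticity in $B$ at time $t_I$ lies within $R_0\e$ of $x_B$. So $\su(s_0)$ has degree $+1$. By Lemma \ref{known}(i) and continuity,
$$
\su(s)=e^{i\alpha(s)}U(\cdot-\xi(s)),\qquad\xi(s_0)=0 .
$$
Here $\alpha,\xi\in H^1(0,\Theta)$, because $(\alpha,\xi)\mapsto e^{i\alpha}U(\cdot-\xi)$ is an immersion into $L^2_{\rm loc}$.

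\smallskip{\it Step 2: the friction.}
For $z\in\R^2$ let $\mathcal A_z$ be the set of square integrable pairs of the form $(-z\cdot\nabla U+ipU,\nabla p)$. It contains the pair $Z_z$ given by $p=z\cdot\tj(U)$, and it is a translate of the closed subspace $\mathcal A_0=\{(ipU,\nabla p):p\in H^1(\R^2)\}$. Let $\sw_z$ be the element of $\mathcal A_z$ orthogonal to $\mathcal A_0$. It depends linearly on $z$. By \eqref{beta} and rotational symmetry, $\|\sw_z\|^2=2\pi\beta|z|^2$.

Up to a translation and a phase, $\sw(s)\in\mathcal A_{\dot\xi(s)}$. The equation in \eqref{conlim} says that $\sw(s)$ is orthogonal to $\mathcal A_0$. Hence $\sw(s)=\sw_{\dot\xi(s)}$ for a.e.\ $s$. In the limit,
$$
z\cdot\int\Gamma=\int\la\sw_{\dot\xi},Z_z\ra=\int\la\sw_{\dot\xi},\sw_z\ra,\qquad m=\mu\,\dot\xi+\nabla^\perp\big((1-\gamma)p\big).
$$
Therefore
\begin{equation}\label{drag}
\int_{\R^2}|\sw|^2=2\pi\beta|\dot\xi|^2,\qquad\int_{\R^2}\Gamma=2\pi\beta\dot\xi,\qquad\int_{\R^2}m=2\pi\dot\xi .
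\end{equation}
In particular $|\xi|\le C\Theta\sqrt\Lambda$. This gives \eqref{s1} in the limit, with $\delta/2$ in place of $\delta$, once $R$ is large in terms of $\Lambda$, $\Theta$ and $\delta$.

\smallskip{\it Step 3: the driving force is constant on $I$.}
We use the original variables in this step. Let $\zeta_\rho$ be a cutoff that equals one on $B_\rho(x_B)$ and is supported in $B_{2\rho}(x_B)$. Put
$$
F_\e(t)=\frac1{2\pi}\int\zeta_\rho\Phi .
$$
Let $t\in I$ be a good time and let $A=B_{2\rho}(x_B)\setminus B_\rho(x_B)$. By \eqref{free} and \eqref{q2},
$$
\int_Aq\le\e^2\rho^{-2}n^C,\qquad\mbox{and so}\qquad\|j\|_{L^4(A)}\le\rho^{-1/2}n^C .
$$
Also $\int\zeta_\rho|b||j|\le\rho^{1/2}n^C$ by \eqref{good}. Hence \eqref{force} and \eqref{ptw} give
\begin{equation}\label{flux}
2\pi NF_\e(t)=\int_A\big(j\otimes j-\tfrac12|j|^2{\rm Id}\big)\nabla\zeta_\rho+o(1).
\end{equation}

Let primes denote values at $t_I$, and $[u]=u'-u$ as before. Since $I$ is admissible, $\|[u]\|_2+\e\|[a]\|_2\le C\Theta\e n$. A direct computation gives
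$$
[j]+[a]=\nabla\la iu,u'\ra+Q,\qquad Q=\la i[u],Du+D'u'\ra+(1-\la u,u'\ra)[a].
$$
We have $|1-\la u,u'\ra|\le1-|u|^2+|[u]|$. So $\|Q\|_1\le\e n^C$ and $\|Q\|_2\le n^C$, whence $\|Q\|_{3/2}\le\e^{1/3}n^C$. Taking the curl and using \eqref{eq},
$$
N(1-\Delta)[h_\kappa]=\nabla\times\big(Q-\e^2N[w^a]\big)-N[H],\qquad[h_\kappa]\in H^1_0 .
$$
Lemma \ref{known}(iii) and \eqref{good} yield $\|[j]\|_{3/2}\le\e^{1/3}n^C$. By \eqref{flux} and H\"older's inequality,
\begin{equation}\label{const}
|F_\e(t)-F_\e(t_I)|\le\rho^{-3/2}\e^{1/3}n^C+o(1)=o(1),
\end{equation}
uniformly over the good times $t\in I$.

\smallskip{\it Step 4: the equation of motion.}
If $B_{R\e}(x_B)\times I$ misses the support of $Y$, then \eqref{s2} is trivial. We may therefore assume that $x_B$ stays in a compact subset of one grain, and choose the axes along $e_l$ and $e_l^\perp$. We may also assume that $x_B/\e$ converges modulo $\ell\mathbb Z^2$ to some $y^0$. Put $\overline W(y)=\bar g(y_1^0+y_1)+\bar g(y_2^0+y_2)$. The blown-up pinning force $\e P\nabla W_\kappa$ converges in $L^1_{\rm loc}$ to a density whose integral over $\R^2$ is $2\pi\nabla\overline W(\xi)$.

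Let $R'$ be large. By Step 1, the $L^2$ norm of $\tj$ on $B_{R'\e}(x_B)\setminus B_{R'\e/2}(x_B)$ is bounded at good times, with a bound independent of $R'$ for small $\e$. Apply \eqref{q2} with a cutoff that equals one for $R'\e\le|x-x_B|\le2\rho$. This gives
$$
\int_{B_{2\rho}(x_B)\setminus B_{R'\e}(x_B)}q\le CR'^{-2}+o(1)\qquad\mbox{at good times}.
$$
By \eqref{q1} and \eqref{crude}, the bad times contribute $o(1)$ to the average of $\int_{B_{2\rho}(x_B)}q$ over $I$. By \eqref{ptw} and tameness, they also contribute $o(1)$ to the average of $|F_\e|$. For the same reason the region $|x-x_B|>R'\e$ contributes at most $C\sqrt\Lambda/R'+o(1)$ to that average.

Letting $\e\to0$ and then $R'\to\infty$, we conclude from \eqref{drag} that $F_\e$ converges to $\beta\dot\xi+\nabla\overline W(\xi)$ in the sense of distributions in $s$. By \eqref{const} the limit is a constant vector $F$. Thus
\begin{equation}\label{ode}
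\beta\dot\xi=F-\nabla\overline W(\xi).
\end{equation}
By \eqref{conlim} and \eqref{drag}, $|F|\le C\sqrt\Lambda$, with $C$ independent of $\Theta$.

\smallskip{\it Step 5: conclusion.}
The two components of \eqref{ode} decouple. If $|F_i|\le J_c$, the right side has a zero in every period, so $\xi_i$ moves by at most $\ell$. Otherwise $\xi_i$ crosses each period in the time $\ell/|v(F_i)|$. Moreover $\beta|\dot\xi|^2=F\cdot\dot\xi-\frac{\rm d}{{\rm d}s}\overline W(\xi)$. Hence
$$
\frac1\Theta\int_0^\Theta\dot\xi=\V(F)+O(\Theta^{-1}),\qquad\frac1\Theta\int_0^\Theta\beta|\dot\xi|^2=F\cdot\V(F)+O(\sqrt\Lambda\,\Theta^{-1}).
$$
After the blow-up, $Y$ and $X=\V(Y)$ converge to constants. By \eqref{drag}, \eqref{ode} and the monotonicity of $\V$, the left side of \eqref{s2}, evaluated for the limit and with $R=\infty$, equals
$$
2\pi\Big(Y\cdot X-(F-Y)\cdot(\V(F)-\V(Y))\Big)+O(\sqrt\Lambda\,\Theta^{-1})\le2\pi\,Y\cdot X+C\sqrt\Lambda\,\Theta^{-1}.
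$$
Choose $\Theta$ so that the last term is at most $\delta/4$. For all possible limits, $\xi$ and $\dot\xi$ are bounded in terms of $\Lambda$ and $\Theta$, and $\sw=\sw_{\dot\xi}$ lies in a fixed two-dimensional space up to a translation and a phase. So we can choose $R$, the same for all of them, such that the region $|y|>R$ contributes at most $\delta/4$.

If \eqref{s1} or \eqref{s2} failed along a sequence of tame pairs for this choice, Step 1 and the weak lower semicontinuity of $\int|w|^2$ would give a contradiction.
\end{proof}

\subsection{Passage to the limit}

\begin{lemma}\label{minty}
Let $t_1\le T$, let $Y$ be continuous with compact support in $(\bigcup_l\Omega_l)\times(0,t_1)$, and let $X=\V(Y)$. Then
$$
\limsup_{\e\to0}\frac1n\int_0^{t_1}\!\!\int_\Omega\big(-|w|^2+Y\cdot m+X\cdot\Phi\big)\le\int_0^{t_1}\!\!\int_\Omega Y\cdot X .
$$
\end{lemma}
\begin{proof}
Fix $\Lambda$ and $\delta$, take $\Theta$ and $R$ from Lemma \ref{single}, and consider the tame pairs with $I\subset(0,t_1)$. The cylinders $B_{R\e}(x_B)\times I$ are disjoint. By \eqref{s2}, Lemma \ref{simple}(ii) and $Y\cdot X\ge0$, their total contribution is at most $\int\!\!\int Y\cdot X+C\delta+o(1)$.

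Outside these cylinders the integrand is at most $Cq$ on the support of $Y$, by \eqref{ptw}, and is nonpositive elsewhere. By \eqref{apriori}, the intervals that are not admissible have total length $O(1/n)$. By \eqref{apriori} and Lemma \ref{simple}(ii),
$$
\sum_{\rm tame}|I|\ge\frac{n|\Omega|t_1}{2\pi}-\frac{Cn}\Lambda-o(n).
$$
Apply \eqref{q1} with a cutoff that vanishes on the discs $B_{R\e/2}(x_B)$ and equals one on the part of the support of $Y$ outside the discs $B_{R\e}(x_B)$. By Lemma \ref{simple}(iii) and \eqref{s1}, the integral of $q$ over this part is at most
$$
C\Big(n|\Omega|t_1-(2\pi-\delta)\sum_{\rm tame}|I|\Big)+\frac{Cn}{R^2}+o(n)\le Cn\Big(\delta+\frac1\Lambda\Big)+o(n).
$$
Let $\e\to0$, then $\delta\to0$ and $\Lambda\to\infty$.
\end{proof}

We now take limits along a subsequence. At good times, $\|\nabla h_\kappa-{\bf k}\|_1\le CL/n$ by \eqref{good}. By \eqref{crude} and \eqref{eq}, the bad times contribute $o(1)$ to the space-time norms of $h_\kappa$ in $L^2$ and of $\nabla h_\kappa$ in $L^1$. So, by \eqref{apriori}, $h_\kappa\rightharpoonup h$ and $1_{\rm good}{\bf k}\rightharpoonup\nabla h$ in $L^2(\Omega\times(0,T))$, for some $h\in L^\infty(0,T;H_0^1)$. The boundary condition is obtained by extending $h_\kappa$ by zero.

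By \eqref{eq}, ${\bf J}_\kappa=j/N\to{\bf J}=-\nabla^\perp h$ in the sense of distributions. The same holds for $\tj/N$, since $\|\tj-j\|_1\le\e n^C$. By Helly's theorem we may assume that $\frac1n\int_0^t\D\to\overline\D(t)$ for every $t$. Then \eqref{sharp} gives, for a.e.\ $t$,
\begin{equation}\label{enlim}
\frac12\|h(t)\|_{H^1}^2+\overline\D(t)\le-\int_0^t\!\!\int_\Omega h\,\partial_tH .
\end{equation}

By \eqref{q1} and Lemma \ref{simple}(iii), the weak limit of $q/n$ in $\Omega\times(0,T)$ has bounded density. By \eqref{ptw} and \eqref{apriori}, $m/n$ and $\Phi/n$ therefore converge as measures to functions $\overline m$ and $\overline\Phi$ in $L^2(\Omega\times(0,T))$.

Divide \eqref{force} by $nN$ and integrate in time. The integrals of $|S|$ and $|b-n||j|$ are $O(nL)=o(nN)$, and the term containing $w^a$ is at most $\e n^C$. Only the term $n\,j^\perp$ survives, and so
$$
\overline\Phi=-\nabla h .
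$$
Next divide the second identity in \eqref{far} by $N$. We have ${\bf E}_\kappa=-\partial_ta/N$, and $|\tj_0|/N\le C|w|/n\to0$ in $L^2$. Hence
\begin{equation}\label{Elim}
{\bf E}_\kappa\to\partial_t{\bf J}+\overline m^\perp .
\end{equation}
Faraday's law $\partial_t(h_\kappa+H)+\nabla\times{\bf E}_\kappa=0$ now gives
$$
\partial_t(h-\Delta h+H)+\nabla\cdot\overline m=0 .
$$
Thus $h\in H^1(0,T;H^1_0)$, and $h(0)=0$ by \eqref{enlim}. Testing this equation with $h$ and comparing with \eqref{enlim}, we obtain, for a.e.\ $t$,
\begin{equation}\label{upper}
\overline\D(t)\le-\int_0^t\!\!\int_\Omega\overline m\cdot\nabla h .
\end{equation}
On the other hand, Lemma \ref{minty} gives
\begin{equation}\label{low}
\overline\D(t)\ge\int_0^t\!\!\int_\Omega\big(Y\cdot\overline m-\V(Y)\cdot\nabla h-Y\cdot\V(Y)\big).
\end{equation}
Since $\V$ is continuous in $F$ and grows linearly, this extends by density to all $Y\in L^2$. Combining \eqref{upper} and \eqref{low},
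$$
\int_0^t\!\!\int_\Omega\big(\overline m-\V(Y)\big)\cdot(-\nabla h-Y)\ge0 .
$$
Take $Y=-\nabla h+\tau Z$ with $Z\in L^2$, divide by $|\tau|$ and let $\tau\to0$ from both sides. This gives $\overline m=\V(-\nabla h)$. Hence $h$ is the solution of \eqref{lim}, and the whole family converges. Since $v$ is odd, $\overline m^\perp=\V({\bf J})$, and \eqref{Elim} is the asserted limit of ${\bf E}_\kappa$.

Finally, $Y=-\nabla h$ in \eqref{low} shows that \eqref{upper}, and hence \eqref{enlim}, is an equality. Integrating \eqref{sharp} over the good times, we find that the $L^2$ norms of $h_\kappa$ and $1_{\rm good}{\bf k}$ converge to those of their weak limits. So $h_\kappa\to h$ in $L^2$ and $\nabla h_\kappa\to\nabla h$ in $L^1$. By \eqref{eq}, ${\bf J}_\kappa\to{\bf J}$ in $L^1$. This proves Theorem \ref{T1}.\qed

\section{Proof of Theorem \ref{T2}}
\setcounter{equation}{0}

Part (i) is a penalization argument of the kind used in \cite{BP}. The function $h=h_{\nu,\lambda}$ solves
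$$
\partial_t(h-\lambda^2\Delta h+H)=\nu^{-1}\nabla\cdot\V(\nabla h)\qquad\mbox{in }\Omega .
$$
We have $\V=\nabla_F\mathcal R$, where $\mathcal R(x,F)\ge0$ is convex in $F$, grows quadratically, and vanishes exactly when $|F\cdot e_l|,|F\cdot e_l^\perp|\le J_c$. Testing with $\partial_th$ gives
$$
\int_0^t\big(\|\partial_th\|_2^2+\lambda^2\|\partial_t\nabla h\|_2^2\big)+\frac1\nu\int_\Omega\mathcal R(\nabla h(t))\le C .
$$
So $h_{\nu,\lambda}$ is bounded in $H^1(0,T;L^2)\cap L^\infty(0,T;H^1_0)$, and is precompact in $C([0,T];L^2)$. By lower semicontinuity, every limit takes values in $\mathcal K_{\rm gr}$.

If $z(t)\in\mathcal K_{\rm gr}$ for all $t$, then $\V(\nabla z)=0$, and so $\V(\nabla h)\cdot\nabla(z-h)\le0$. Testing with $z-h$ gives
$$
\int_0^T\!\!\int_\Omega\partial_t(h+H)(z-h)\ge-C\lambda .
$$
Hence every limit solves \eqref{bean}. The solution is unique, as one sees by using each of two solutions as a test function for the other. This proves (i).

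For (ii), let $\sigma>0$. Take a square $Q\supset\overline\Omega$, a finite $\sigma$-net in $Q$, and all segments joining two points of the net. Remove small neighbourhoods of the net points and of the crossing points, so that each segment loses length at most $\sigma$. Thicken the remaining pieces to disjoint open rectangles. The intersection of each rectangle with $\Omega$ is a grain, with $e_l$ parallel to its segment. The interior of the rest of $\Omega$ is one more grain.

Clearly $\mathcal K_{\rm iso}\subset\mathcal K_{\rm gr}$. Conversely, let $z\in\mathcal K_{\rm gr}$ be extended by zero. It is $\sqrt2J_c$-Lipschitz, and $J_c$-Lipschitz along each remaining piece of a segment. Therefore
$$
|z(x)-z(y)|\le J_c|x-y|+C\sigma\qquad\mbox{for }x,y\in Q .
$$
Truncate the function $\inf_{y\in Q}(z(y)+J_c|x-y|)$ between $\pm J_c\,{\rm dist}(x,\R^2\setminus\Omega)$. The result $\tilde z$ lies in $\mathcal K_{\rm iso}$, and $\|\tilde z-z\|_\infty\le C\sigma$.

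Let $h_\sigma$ and $h$ solve \eqref{bean} for $\mathcal K_{\rm gr}$ and $\mathcal K_{\rm iso}$, respectively. Use $h$ as a test function for $h_\sigma$, and $\tilde h_\sigma$ as a test function for $h$. Adding the two inequalities gives
$$
\frac12\frac{\rm d}{{\rm d}t}\|h_\sigma-h\|_2^2\le C\sigma\|\partial_t(h+H)\|_1 .
$$
Thus $\sup_{t\le T}\|h_\sigma-h\|_2^2\le C\sigma$, which proves (ii).\qed

\end{document}
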